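# Blow up at a prescribed rate for wave maps from a curved background to $S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite time blow up for wave maps from an arbitrary smooth $(2+1)$-dimensional spacetime into a two-sphere with an arbitrary metric. No symmetry is assumed. A degree one harmonic map concentrates at a given point, at a scale $\mu(t)$ prescribed in advance. Every power $\mu=t^{1+\nu}$ with $\nu>0$ occurs, with a solution of class $H^{1+\nu-}$. For co-rotational maps from $S^2\times\mathbb R$ to $S^2$ this extends Shahshahani's range $\frac12<\nu\le1$ to all $\nu>0$. We also obtain oscillating scales, bubbles which rotate without limit, and $C^\infty$ solutions which blow up faster than any given rate.

## 1. Introduction

### 1.1. Set-up and History

Let $M$ be a surface without boundary, let $g_t$, $|t|<1$, be a smooth family of Riemannian metrics on $M$, and set $\mathbf g=-dt^2+g_t$. Every Lorentzian three-manifold is locally of this form. The target is $S^2=\mathbb C\cup\{\infty\}$ with any smooth metric $h$. By uniformization we may write $h=\kappa(w)|dw|^2$, and after a translation of $w$,

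$$\int_{\mathbb C}w\,\kappa(w)\,dA(w)=0.\tag{1.1}$$

With $\Box$ the wave operator of $\mathbf g$, a map $U$ is a wave map if

$$\mathcal T(U):=\big(\Box U+\Gamma(U)\,\mathbf g^{\alpha\beta}\partial_\alpha U\partial_\beta U\big)\partial_w=0,\qquad \Gamma=\partial_w\log\kappa.\tag{1.2}$$

In the coordinate $u=1/w$ the equation has the same form, with a smooth coefficient $\tilde\Gamma$. If $M$ and the target are round unit spheres and $U=\tan(\Theta(t,r)/2)e^{i\theta}$ is co-rotational, it reduces to

$$-\Theta_{tt}+\Theta_{rr}+\cot r\,\Theta_r=\frac{\sin2\Theta}{2\sin^2r}.\tag{1.3}$$

Throughout, the singularity forms as $t\downarrow0$.

On Minkowski space, Krieger, Schlag and Tataru [KST] constructed co-rotational solutions concentrating at the scale $t^{1+\nu}$ for $\nu>\frac12$. Gao and Krieger [GK] reached all $\nu>0$, which is the full polynomial range by Struwe's theorem [St]. Cârstea [Ca] and Gao [G] treated targets of revolution, and Krieger, Miao and Schlag [KMS] treated non-equivariant perturbations for small $\nu$. Other blow up regimes appear in [RS], [RR], [JLR], [Je], and bubble trees in equivariance class two in [JK], [KP]. Recently Colbrook [Co] constructed smooth solutions on Minkowski space at the scale $e^{-1/t}$, without symmetry, for a large class of targets which includes every $(S^2,h)$.

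Less is known on curved backgrounds. Shahshahani [Sh] constructed solutions of (1.3) at the scale $t^{1+\nu}$ for $\frac12<\nu\le1$. The upper bound comes from treating the curvature terms as perturbations of the flat equation. A similar restriction occurs for the focusing wave equation in [NS]. We remove both bounds on $\nu$, the symmetry of the domain and the target, and the restriction to power laws.

### 1.2. General Outline

The scale $\mu$ may be complex, so its argument prescribes a rotation of the bubble. We denote by $\ell(t)$ the time over which $\mu$ changes by a bounded factor.

**Definition 1.** Let $\ell$ be smooth on $(0,1]$ with $0<\ell\le t$, and put $m(t)=\exp(-\int_t^1ds/\ell(s))$. Assume one of the following:

- **(P)** $\ell=t$, so that $m=t$.
- **(F)** $\ell$ is nondecreasing, $\ell=o(t)$, $|\ell^{(k)}|\le C_k\ell^{1-k}$ for all $k$, and $\ell\ge c_\epsilon m^\epsilon$ for all $\epsilon>0$.

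A smooth $\mu:(0,1]\to\mathbb C\setminus\{0\}$ is *admissible with exponent $\nu>0$* if, for all $k$ and all $\epsilon>0$,
$$|\mu^{(k)}|\le C_k\ell^{-k}|\mu|,\qquad|\mu|\le C_\epsilon\,\ell\,m^{\nu-\epsilon}.$$

Only small $t$ matters. In case (F), $m=O(t^N)$ for every $N$.

Fix $p\in M$. Let $z=x^1+ix^2=re^{i\theta}$ be normal coordinates for $g_t$ at $p$, depending smoothly on $t$, and let $Q_\mu=z/\mu(t)$. To subtract maps we embed $S^2$ in $\mathbb R^3$.

**Theorem 1.** *Let $\mu$ be admissible with exponent $\nu>0$. There are $t_0>0$ and a solution $U$ of (1.2) on $(0,t_0]\times M$, equal to $\infty$ outside any prescribed neighborhood of $p$, with the following properties.*

*(i) In case (P), $(U,\partial_tU)\in C((0,t_0];H^{1+s}_{\rm loc}\times H^s_{\rm loc})$ for every $s<\nu$. In case (F), $U$ is $C^\infty$.*

*(ii) For every $\epsilon>0$,*
$$\|U-Q_\mu\|_{L^\infty(r<t)}+\|\partial_{t,x}(U-Q_\mu)\|_{L^2(r<t)}\le C_\epsilon\,m(3t)^{\nu-\epsilon}.$$

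*In particular, the energy $\frac12\int_{r<t}|\partial_{t,x}U|^2$ tends to the area of $(S^2,h)$, and $U$ blows up at $(0,p)$.*

Since the solutions are constant away from $p$, they can be patched. One obtains simultaneous blow up at any finite set of points, with an independent scale at each. In the setting of [Sh] we also retain the logarithmic energy bound proved there.

**Corollary 1.** *For every $\nu>0$, equation (1.3) has a solution*
$$\Theta=2\arctan(t^{-1-\nu}r)+\mathcal R$$
*which defines a wave map of class $H^{1+\nu-}$ on $(0,t_0]\times S^2$ and satisfies*
$$\int_0^t\Big(\mathcal R_t^2+\mathcal R_r^2+\frac{\sin^2\mathcal R}{\sin^2r}\Big)\sin r\,dr\lesssim t^{2\nu}|\log t|^2.$$

Other admissible scales include $t^{1+\nu}|\log t|^a$, $t^{3+\sin\log\log(1/t)}$, $\exp(-t^{-a})$ with $a>0$, and $\exp(-e^{1/t})$. The next two consequences appear to be new even for maps from Minkowski space to the round sphere.

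*The bubble need not be unique.* Take $\mu=e^{-(1+i)/t}$ and $\ell=t^2$. The solution is smooth, and the maps $U(t,|\mu(t)|\,\cdot)$ accumulate at every rotation $z\mapsto e^{i\phi}z$. Engelstein and Mendelson [EM] found non-uniqueness of bubbling for a specially constructed target.

*Smooth solutions can blow up arbitrarily fast.* Given $1\ge\epsilon_j\downarrow0$, put
$$t(s)=\sum_{j\ge1}2^{-j}e^{-\epsilon_js},\qquad\ell=-\frac{dt}{ds},\qquad\mu=\ell m.$$
Then $m=e^{-s}$, $\ell\partial_t=-\partial_s$, $|\partial_s^k\ell|\le\ell$, $\ell/t\to0$, and $\ell\ge2^{-j}\epsilon_jm^{\epsilon_j}$. So (F) holds and $\mu$ is admissible. Moreover $\mu\le e^{-1/\epsilon_j}$ when $t<2^{-j}/e$. Thus $\mu$ can be made smaller near $t=0$ than any given positive nondecreasing function.

We do not treat scales $t^{1+o(1)}$, such as that of [RR], or the higher dimensional targets of [Co]. We make no claim about stability.

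### 1.3. Overview of the Proof

In Section 2 we construct an approximate solution whose error vanishes to infinite order. As in [KST] and [Sh], we alternate elliptic corrections near the bubble with hyperbolic corrections away from it. Here the hyperbolic step inverts the curved wave operator exactly. Its errors are measured by $m(v)$, where $v$ is the advanced time of $\mathbf g$. Causality preserves this weight however fast $m$ decays, which is why the rate has no upper bound.

Section 3 derives the equation for the remainder, and Section 4 solves its linear part by an energy estimate which replaces the distorted Fourier transform. Section 5 closes a contraction argument. At that stage we use only one derivative transversal to the light cone, which allows $\nu$ to be small. The remaining regularity is recovered from a transport equation. The auxiliary lemmas are proved in the appendix.

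Several ingredients have precedents. The normalization (1.1) and the cancellation of Taylor coefficients by plane waves appear, on flat space, in [Co]. For the focusing wave equation, Kadar [Ka] uses conormal bounds in place of expansions and controls the scale by radiation, and oscillating scales go back to [DHKS]. The factorization of the linearized operator is central in [RS] and [RR]. Energy estimates adapted to a shrinking profile occur in [BMP] and [Co]. Our mixed norm estimates at the cone are of the kind used in [LR].

## 2. The Profile Modifier

We work in $t\ge0$, and all bounds are required only near the origin $(t,z)=(0,0)$. The notation $A\lesssim m^{\gamma-}$ means $A\le C_\epsilon m^{\gamma-\epsilon}$ for every $\epsilon>0$, and $m$ without an argument is $m(t)$. We use the auxiliary variables
$$y=\frac z\mu,\quad b=\frac{|\mu|}\ell,\quad\hat r=|\mu|\langle y\rangle,\quad\omega=\min\Big(1,\frac{\hat r}\ell\Big),\quad\rho=\sqrt{t^2+r^2},\quad q=t-r,$$
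where $\langle y\rangle=(1+|y|^2)^{1/2}$. Definition 1 gives
$$m\le t,\qquad m(t/2)\le\tfrac12m(t),\qquad t/\ell\lesssim m^{0-},\qquad m^C\lesssim b\lesssim m^{\nu-}.\tag{2.1}$$
Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j=\chi(2^{j+2}r/\ell)$ for $j=1,2,3$. The *inner region* is $\mathcal I=\{r\le\ell/4\}$. There $\omega=b\langle y\rangle$.

**Coordinates.** In the normal coordinates,
$$\mathbf g^{00}=-1,\quad\mathbf g^{0i}=O(r),\quad\mathbf g^{ij}=\delta^{ij}+O(r^2),\quad|\det\mathbf g|=1+O(r^2).\tag{2.2}$$
Hence, with $\Delta$ the flat Laplacian, $\Box-\Delta$ is a second order operator in the fields $\partial_t$, $x^i\partial_j$, with smooth coefficients.

Write $a\in S^j$ if $|\partial^\alpha a|\lesssim\rho^{j-|\alpha|}$ for all $\alpha$. The null geodesic leaving the axis $z=0$ at time $t-r$ in direction $\theta$ is at time $t$ at a point $re^{i\theta}+r^2H(t,r,\theta)$, with $H$ smooth. Choose $\zeta\in C_c^\infty(\frac13,3)$ equal to $1$ on $[\frac12,2]$, and change coordinates by
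$$z_{\rm old}=z+\zeta(r/t)\,r^2H(t,r,\theta).$$
The added term lies in $S^2$, so $\mathbf g$ is now the Minkowski metric plus $S^1$. Nothing changes for $r\le t/3$ or $r\ge3t$. For $\frac12\le r/t\le2$, the level sets of $q$ are future light cones of points on the axis, and $\theta$ is constant along their generators. We use these coordinates from now on.

Let $v=t+r+O(r^2)$ be the function equal to $\tau$ on the past light cone of $(\tau,0)$. Since $\ell$ is nondecreasing, $m(v)\approx m(t)$ in $\mathcal I$. Set
$$\Omega_\tau=\{t>0,\ v<\tau\},\qquad B_\tau=\Omega_\tau\setminus\Omega_{\tau/2},\qquad K_\tau=B_\tau\cap\{|q|<\tau/16\}.$$

**Function spaces.** Let $Z$ range over $t\partial_t+x^i\partial_i$, $\partial_\theta$ and $t\partial_i+x^i\partial_t$. Let $\partial_{\tan}=(\partial_t+\partial_r,\ r^{-1}\partial_\theta)$. Define
$$E_\tau(u)=\tau^{-\frac12}\|\partial u\|_{L^2(B_\tau)}+\tau^{-\frac32}\|u\|_{L^2(B_\tau)}+\operatorname*{ess\,sup}_{q_0}\|\partial_{\tan}u\|_{L^2(K_\tau\cap\{q=q_0\})},$$
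$$F_\tau(f)=\tau^{\frac12}\|f\|_{L^2(B_\tau)}.$$
Put $E^k_\tau(u)=\sum_{|\alpha|\le k}E_\tau(Z^\alpha u)$, and define $F^k_\tau$ likewise. We will use that
$$|a|\lesssim m(v)^{-d},\quad F_\tau(f)\lesssim m(\tau)^\gamma\text{ for all }\tau,\quad\gamma>d\ge0\quad\Longrightarrow\quad F_\tau(af)\lesssim m(\tau)^{\gamma-d}.\tag{2.3}$$
To see this, let $m(\tau_i)=2^{-i}m(\tau)$ and sum over the layers $\{\tau_{i+1}\le v<\tau_i\}\subset B_{\tau_i}$.

**Definition 2.** For $\gamma>0$, we write $u\in\mathcal X^\gamma$ if $E^k_\tau(u)\lesssim m(\tau)^{\gamma-}$ for all $k$, and $f\in\mathcal Y^\gamma$ if $F^k_\tau(f)\lesssim m(\tau)^{\gamma-}$ for all $k$.

Our first approximation is the truncated bubble $Q$ defined by $1/Q=\chi_2\,\mu/z$. It equals $Q_\mu$ on $\operatorname{supp}\chi_3$ and $\infty$ on $\operatorname{supp}(1-\chi_1)$. Corrections will be sections of $Q^*TS^2$, with connection $D$. Vector fields act on sections covariantly. Where $|y|\ge1$ we identify a section with its component along $\partial_u$.

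Let $V$ range over $\ell\partial_t$ and $\hat r\partial_i$. We write $\xi=O_V(a)$ if $|V^\alpha\xi|\lesssim a$ in $\mathcal I$ for all $\alpha$.

**Definition 3.** For sections $\xi,e$ and $j\ge0$,

- $\xi\in\mathcal X^\gamma_j$ if $\xi=O_V(m^{\gamma-}\omega^j)$ and $(1-\chi_1)\xi\in\mathcal X^\gamma$;
- $e\in\mathcal Y^\gamma_j$ if $e=O_V(\ell^{-2}m^{\gamma-}\omega^j)$ and $(1-\chi_1)e\in\mathcal Y^\gamma$.

Where $r\approx\ell$ the two types of bound are equivalent, by (2.1) and Sobolev embedding.

**The equation for the correction.** Let $\operatorname{Exp}$ be the exponential map of an auxiliary metric on $S^2$ which equals $|du|^2$ near $u=0$. For $U=\operatorname{Exp}_Q\xi$ with $\xi$ small, let $e(\xi)$ be the pull-back of $\mathcal T(U)$ by the fiber derivative of $\operatorname{Exp}$. The chain rule and the linearization formula for $\mathcal T$ give
$$e(\xi)=\mathcal T(Q)+\mathcal J\xi+\mathcal N(\xi),\qquad\mathcal J\xi=D^\alpha D_\alpha\xi+\mathbf g^{\alpha\beta}R(\xi,\partial_\alpha Q)\partial_\beta Q,$$
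$$\mathcal N(\xi)=A_0[\xi,\mathcal T(Q)]+\mathbf g^{\alpha\beta}\big(A_1[\xi,\xi,\partial_\alpha Q,\partial_\beta Q]+A_2[\xi,\partial_\alpha Q,D_\beta\xi]+A_3[D_\alpha\xi,D_\beta\xi]\big).\tag{2.4}$$
Here $R$ is the curvature tensor of $h$, and the $A_i$ are real multilinear maps depending smoothly on $(Q,\xi)$. Where $Q\equiv\infty$ and $\xi=u\,\partial_u$, this reads
$$e(\xi)=\Box u+\tilde\Gamma(u)\,\mathbf g^{\alpha\beta}\partial_\alpha u\,\partial_\beta u.\tag{2.5}$$
Since $Q_\mu$ is holomorphic in $z$, (2.2) gives
$$\partial_xQ=O_V(\hat r^{-1}\langle y\rangle^{-1}),\qquad\partial_tQ=O_V(\ell^{-1}\langle y\rangle^{-1}),\qquad\mathcal T(Q)=O_V(\ell^{-2}\langle y\rangle^{-1}).\tag{2.6}$$

Let $W=i[D_1,D_2]$. This real function is the Gauss curvature of $h$ at $Q$ times the Jacobian of $Q$. Set
$$L=D_1^2+D_2^2+W=(D_1-iD_2)(D_1+iD_2).$$
On $\operatorname{supp}\chi_3$, conformality gives $\sum_iR(\xi,\partial_iQ)\partial_iQ=W\xi$, and
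$$L(\psi\,\partial_w)=4|\mu|^{-2}\kappa(y)^{-1}\partial_y\big(\kappa(y)\,\partial_{\bar y}\psi\big)\,\partial_w.\tag{2.7}$$
By (2.2) and (2.6), the curvature term in $\mathcal J$ is $W+O_V(\ell^{-2})$. Writing $\mathrm{Diff}_V^n$ for operators of order $n$ in $V$ with coefficients $O_V(1)$, we have in $\mathcal I$
$$\mathcal J-L\in\ell^{-2}\mathrm{Diff}_V^2,\qquad\mathcal J-\Box\in\hat r^{-2}\langle y\rangle^{-1}\mathrm{Diff}_V^1\ \text{ where }|y|\ge1.\tag{2.8}$$

We record two mapping properties. First, $\mathcal J:\mathcal X^\gamma_{j+2}\to\mathcal Y^\gamma_j$. Second,
$$\xi,\tilde\xi\in\mathcal X^\nu_1,\quad\xi-\tilde\xi\in\mathcal X^\gamma_1\quad\Longrightarrow\quad\mathcal N(\xi)-\mathcal N(\tilde\xi)\in\mathcal Y_0^{\gamma+\nu}.\tag{2.9}$$
In $\mathcal I$ these follow from (2.4) and (2.6), since $\omega/\hat r=1/\ell$ and $\omega/\langle y\rangle=b$. Elsewhere they follow from (2.5) and Lemma 4.

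**Theorem 2.** *There is $\xi^a\in\mathcal X_1^\nu$ such that $\xi^a=O_V(\omega^2)$ and $e(\xi^a)\in\mathcal Y_0^\gamma$ for every $\gamma$.*

*Proof.* In the variables $(t,y)$, the fields $\ell\partial_t$ and $\langle y\rangle\nabla_y$ generate the same operators as the fields $V$. Also $|\partial_w|_h\approx\langle y\rangle^{-2}$ along $Q_\mu$, and $\kappa^{\pm1}$ are symbols of order $\mp4$. We may therefore invert (2.7) by two applications of Lemma 3, with $t$ as a parameter.

*Step 0: the first correction.* Insert $U=z/\mu$ in (1.2). The flat spatial terms vanish. In the other terms, replace each coefficient by its Taylor term at $x=0$ of the lowest degree allowed by (2.2). On $\operatorname{supp}\chi_3$ this gives
$$\mathcal T(Q)=g_0\,\partial_w+O_V(\ell^{-2}|\mu|),\qquad g_0=p_1+\Gamma(y)p_2.$$
Here $p_n$ is a homogeneous polynomial of degree $n$ in $(y,\bar y)$, with time-dependent coefficients $O_V(\ell^{-2})$. The symbol $\kappa g_0$ has order $-3$, and by (1.1)
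$$\int\kappa g_0\,dA=\int\kappa\,(p_1-\partial_yp_2)\,dA=0.$$
Lemma 3 gives $\psi_0$ with $L(\psi_0\partial_w)=-g_0\partial_w$, where $b^{-2}\psi_0$ is a symbol of order $3+\delta$ for every $\delta>0$. Thus
$$\xi_1:=\chi_3\psi_0\partial_w=O_V(b^2\langle y\rangle^{1+\delta}).$$
Since $\langle y\rangle\lesssim m^{-C}$ in $\mathcal I$, we have $\xi_1\in\mathcal X_1^\nu$ and $\xi_1=O_V(\omega^2)$. The new error is
$$\begin{aligned}e(\xi_1)={}&(1-\chi_3)\mathcal T(Q)+[L,\chi_3]\psi_0\partial_w+(\mathcal J-L)\xi_1\\&+\chi_3\big(\mathcal T(Q)-g_0\partial_w\big)+\mathcal N(\xi_1).\end{aligned}\tag{2.10}$$
It lies in $\mathcal Y_0^\nu$ by (2.6), (2.8) and (2.9).

*Step 1: for $e\in\mathcal Y^\gamma_j$, with $j\ge0$ an integer, there is $\eta\in\mathcal X^\gamma_{j+2}$ supported in $\operatorname{supp}\chi_3$ such that $e-\mathcal J\eta\in\mathcal Y^\gamma_{j+2}$.*

Write $\chi_3e=g\,\partial_w$. Then $\kappa g$ is a symbol of order $j-2$ and size $\ell^{-2}m^{\gamma-}b^j$. Apply Lemma 3 at the orders $j-2+\delta$ and $j+3+\delta$, where $0<\delta<1$. We obtain $\psi$, independent of $\delta$, with $L(\psi\partial_w)=\chi_3e$ and
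$$\psi\,\partial_w=O_V(m^{\gamma-}\omega^{j+2}\langle y\rangle^\delta)$$
on $\operatorname{supp}\chi_3$. The factor $\langle y\rangle^\delta$ is absorbed in $m^{\gamma-}$. With $\eta=\chi_3\psi\partial_w$,
$$e-\mathcal J\eta=(1-\chi_3^2)e-[L,\chi_3]\psi\partial_w-(\mathcal J-L)\eta.$$
The first two terms are supported where $\omega\approx1$. The last is controlled by (2.8).

*Step 2: for $e\in\mathcal Y^\gamma_0$ there is $\eta'\in\mathcal X^\gamma_2$ such that $e':=e-\mathcal J\eta'\in\mathcal Y^\gamma_j$ for every $j$.*

Iterating Step 1 produces corrections $\eta^{(i)}\in\mathcal X^\gamma_{2i+2}$, $i\ge0$, on a common time interval. As $\delta\to0$, $\chi(\omega/\delta)\eta^{(i)}$ tends to zero in each of the countably many seminorms of $\mathcal X^\gamma_{2i+1}$. For fixed $\delta$ it differs from $\eta^{(i)}$ by an element of every $\mathcal X^\gamma_j$. So if $\delta_i\to0$ fast enough, $\eta'=\sum_i\chi(\omega/\delta_i)\eta^{(i)}$ satisfies
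$$\eta'-\sum_{i<n}\eta^{(i)}\in\mathcal X^\gamma_{2n+2}\quad\text{for all }n.$$
Applying $\mathcal J$ proves the claim.

*Step 3: there is $\eta''\in\mathcal X^\gamma_3$ such that $e'-\mathcal J\eta''\in\mathcal Y_0^{\gamma+\nu}$.*

Put $\chi^*=1-\chi(|y|)$ and $f=\chi^*e'$. In $\mathcal I$ each $Z$ is a combination of the fields $V$ with coefficients $O_V(t\ell^{-1}\omega^{-1})$. Since $e'$ vanishes to all orders in $\omega$, we get $f\in\mathcal Y^\gamma$.

Lemma 5 gives $u\in\mathcal X^\gamma$ with $\Box u=f$. Every element of $\mathcal X^\gamma$ obeys $|\partial^\alpha u|\lesssim t^{-|\alpha|}m^{\gamma-}$ in $\mathcal I$. By Lemma 6 we may subtract a free wave so that
$$u=\partial_zu=\partial_{\bar z}u=\partial_z^2u=\partial_{\bar z}^2u=0\quad\text{on the axis}.$$
As $f$ vanishes near the axis, the equation and (2.2) give $\Delta u=0$ there as well. Taylor's formula now shows that $\eta''=\chi^*u\,\partial_u\in\mathcal X^\gamma_3$. Finally,
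$$e'-\mathcal J\eta''=\big(1-(\chi^*)^2\big)e'-[\Box,\chi^*]u-(\mathcal J-\Box)\eta''.$$
The first two terms are supported in $|y|\le2$, where $\omega\lesssim b$. The third is supported in $\mathcal I$ and is $O_V(\hat r^{-2}\langle y\rangle^{-1}m^{\gamma-}\omega^3)$ by (2.8). All three are $O_V(\ell^{-2}b\,m^{\gamma-})$, as required.

*Step 4: iteration.* Suppose $\xi_n\in\mathcal X_1^\nu$ and $e(\xi_n)\in\mathcal Y_0^{n\nu}$. Steps 2 and 3 give $\eta_n\in\mathcal X_2^{n\nu}$ with $e(\xi_n)-\mathcal J\eta_n\in\mathcal Y_0^{(n+1)\nu}$. By (2.9), $\xi_{n+1}=\xi_n-\eta_n$ satisfies the hypothesis at the next index. Set
$$\xi^a=\xi_1-\sum_{n\ge1}\chi(\rho/\tau_n)\,\eta_n.$$
If $\tau_n\to0$ fast enough, then as in Step 2 we have $\xi^a-\xi_n\in\mathcal X_2^{n\nu}$ for every $n$. The two mapping properties give $e(\xi^a)\in\mathcal Y_0^{n\nu}$ for every $n$. $\square$

## 3. The Perturbed Equation

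We look for an exact solution $\xi=\xi^a+\phi$. Define
$$P=\mathcal J+\chi_1\mathcal N'(\xi^a),\qquad\mathcal M(\phi)=\mathcal N(\xi^a+\phi)-\mathcal N(\xi^a)-\mathcal N'(\xi^a)\phi.$$
The equation $e(\xi)=0$ becomes
$$P\phi=-e(\xi^a)-(1-\chi_1)\mathcal N'(\xi^a)\phi-\mathcal M(\phi).\tag{3.1}$$
The operator $P$ has smooth coefficients away from the origin and equals $\Box$ outside $\mathcal I$. We need three facts about it.

First, put $G^{\alpha\beta}=|\det\mathbf g|^{1/2}\mathbf g^{\alpha\beta}$. Since $\xi^a=O_V(\omega^2)$, (2.4) and (2.6) give
$$|\det\mathbf g|^{1/2}P\phi=P_0\phi+O\big(\ell^{-1}\omega|D\phi|+\ell^{-2}|\phi|\big),\qquad P_0\phi:=D_\alpha(G^{\alpha\beta}D_\beta\phi)+W\phi.\tag{3.2}$$

Second,
$$P-\Box\in\ell^{-2}\mathrm{Diff}^1_V\quad\text{on }\mathcal I\cap\operatorname{supp}(1-\chi_2).\tag{3.3}$$

Third, we can commute with $Z^\alpha$ using (6.3) below. The connection and the lower order terms of $P$ contribute an operator of order at most $|\alpha|$, supported in $\mathcal I$. Its coefficients are bounded by a power of $m^{-1}$, by (2.1). So for $|\alpha|=j\ge1$,
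$$|PZ^\alpha\phi|\lesssim\sum_{|\beta|\le j}\big(|Z^\beta P\phi|+|DZ^\beta\phi|\big)+m^{-C_j}\sum_{|\beta|<j}\big(|DZ^\beta\phi|+|Z^\beta\phi|\big).\tag{3.4}$$

## 4. The Fundamental Solution and Energy Estimates

The potential $W$ has size $|\mu|^{-2}$. Nevertheless, solutions of $P\phi=0$ grow only on the time scale $\ell$. In this section $\|\cdot\|_2$ is the $L^2(dx)$ norm at fixed time.

**Lemma 1.** *For small $t$ and smooth sections $\phi$ supported in $\{r\le t\}$, there is a quadratic functional*
$$\mathcal E(\phi)\approx\|D_t\phi\|_2^2+\|(D_1+iD_2)\phi\|_2^2+\ell^{-2}\|\phi\|_2^2$$
*such that*
$$\|\omega D\phi\|_2\lesssim\mathcal E^{1/2},\qquad\|D\phi\|_2\lesssim\mathcal E^{1/2}+|\mu|^{-1}\|\phi\|_2,\tag{4.1}$$
$$\frac{d\mathcal E}{dt}\lesssim\ell^{-1}\mathcal E+\mathcal E^{1/2}\|P\phi\|_2.\tag{4.2}$$

*Proof.* Put $\beta(\phi)=\|(D_1+iD_2)\phi\|_2$. The factorization of $L$ gives
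$$\beta(\phi)^2=\int\big(|D_x\phi|^2-W|\phi|^2\big)\,dx.$$
Apply this identity to $\min(\delta,\omega)\phi$, with $0<\delta\le1$. Since $|W|\lesssim\hat r^{-2}$ and $|\nabla_x\omega|\le\ell^{-1}$,
$$\|\min(\delta,\omega)D_x\phi\|_2\le\delta\,\beta(\phi)+C\ell^{-1}\|\phi\|_2.\tag{4.3}$$
These two formulas give (4.1) once $\mathcal E$ is constructed.

For a small constant $c$, let $X=\partial_t+X^i\partial_i$, where
$$X^1+iX^2=\chi\Big(\frac r{c\ell}\Big)\frac{\mu'}\mu z.$$
Define
$$J^\alpha=2G^{\alpha\beta}\langle D_\beta\phi,D_X\phi\rangle-X^\alpha\big(G^{\beta\gamma}\langle D_\beta\phi,D_\gamma\phi\rangle-W|\phi|^2\big).$$
By (2.2), and since $\mathbf g$ is Minkowskian up to $O(t)$ on $\{r\le t\}$,
$$-J^0=|D_t\phi|^2+|D_x\phi|^2-W|\phi|^2+2X^i\langle D_t\phi,D_i\phi\rangle+O(t)\big(|D_t\phi|^2+\omega^2|D_x\phi|^2\big).$$
We have $|X^i|\le C\min(2c,\omega)$ with $C$ independent of $c$. By (4.3), if $c$ is small and $\Lambda$ is large, then
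$$\mathcal E=\int\big(-J^0+\Lambda\ell^{-2}|\phi|^2\big)\,dx$$
has the asserted size.

Differentiation gives
$$\partial_\alpha J^\alpha=2\langle P_0\phi,D_X\phi\rangle-\pi^{\alpha\beta}\langle D_\alpha\phi,D_\beta\phi\rangle+\partial_\alpha(X^\alpha W)|\phi|^2+2G^{\alpha\beta}\langle D_\beta\phi,R(\partial_\alpha Q,XQ)\phi\rangle,$$
where
$$\pi^{\alpha\beta}=\partial_\gamma(X^\gamma G^{\alpha\beta})-G^{\gamma\beta}\partial_\gamma X^\alpha-G^{\alpha\gamma}\partial_\gamma X^\beta.$$

On $r\le c\ell$ we have $Xy=0$, so $XQ=0$. There $W$ is $|\mu|^{-2}$ times a function of $y$, and $\partial_iX^i=2\operatorname{Re}(\mu'/\mu)$. Hence $\partial_\alpha(X^\alpha W)=0$ as well. The spatial part of $X$ is conformal there, so its flat contribution to $\pi^{ij}$ cancels, and (2.2) leaves
$$\pi^{00}=O(\ell^{-1}),\qquad\pi^{0i}=O(\omega\ell^{-1}),\qquad\pi^{ij}=O(\omega^2).$$

On $r\ge c\ell$ we have $\omega\approx1$, $\pi=O(\ell^{-1})$, $\partial Q=O(\ell^{-1})$ and $\partial_\alpha(X^\alpha W)=O(\ell^{-3})$.

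Thus the last three terms in $\partial_\alpha J^\alpha$ have integral $O(\mathcal E/\ell)$. The time derivative of $\ell^{-2}\|\phi\|_2^2$ obeys the same bound. Finally $\|D_X\phi\|_2\lesssim\mathcal E^{1/2}$, so (3.2) gives (4.2). $\square$

Fix a small $\tau_0$ such that everything constructed so far is defined on $\Omega_{4\tau_0}$. Given $k,d,N$, put $N_j=N+(k-j)d$. For sections $f$ supported in $\{\rho\le\tau_0/4\}$, define
$$\|f\|_*=\max_{0\le j\le k}\ \sup_{\tau\le\tau_0}\ m(\tau)^{-N_j}F^j_\tau(f).$$

**Lemma 2.** *Fix $k$. Let $d$ be large depending on $k$, and let $N$ be large depending on $k$ and $d$. Then $P\phi=f$ has a solution $\phi=P^{-1}f$ with zero data at $t=0$ such that, for $\tau\le\tau_0$ and $j\le k$,*
$$E^j_\tau\big((1-\chi_2)\phi\big)\lesssim m(\tau)^{N_j-}\|f\|_*,\qquad E^k_\tau(\phi)\lesssim m(\tau)^{N-d}\|f\|_*.\tag{4.4}$$
*The operator $P^{-1}$ does not depend on $k,d,N$. If $f$ vanishes on $\Omega_\tau$, so does $P^{-1}f$.*

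*Proof.* By the approximation described in Lemma 5, it suffices to prove (4.4) for smooth $f$ vanishing near the origin. Then $\phi$ is the classical solution, and the last two assertions pass to the limit. Normalize $\|f\|_*=1$.

Let $\phi_1$ solve $\Box\phi_1=(1-\chi_1)f$ with zero data. Derivatives of the cutoffs cost only powers of $t/\ell$. So (2.1), (2.3) and Lemma 5 give $E^j_\tau(\phi_1)\lesssim m(\tau)^{N_j-}$.

Write $\phi=(1-\chi_2)\phi_1+\phi_2$. Then
$$P\phi_2=f_2:=\chi_1f+[\Box,\chi_2]\phi_1-(P-\Box)\big((1-\chi_2)\phi_1\big).$$
By (3.3), $F^j_\tau(f_2)\lesssim m(\tau)^{N_j-}$. Moreover $f_2$ is supported in $\mathcal I$, where $m(v)\approx m(t)$. Hence $\phi_2$ is supported in $\{r\le t\}$, and
$$\sum_{|\alpha|\le j}\int_0^t\|Z^\alpha f_2\|_2\,dt'\lesssim m(t)^{N_j-}.\tag{4.5}$$

Put $a_j^2=\sum_{|\alpha|\le j}\mathcal E(Z^\alpha\phi_2)$ and $a_{-1}=0$. For $|\beta|=j\ge1$, (4.1) gives $\|Z^\beta\phi_2\|_2\lesssim b^{-1}a_{j-1}$, and then
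$$\|DZ^\beta\phi_2\|_2\lesssim a_j+|\mu|^{-1}b^{-1}a_{j-1}.$$
For $d$ large, (3.4) and (4.2) therefore yield
$$a_j'\le C\ell^{-1}a_j+Cm^{1-d}a_{j-1}+C\sum_{|\alpha|\le j}\|Z^\alpha f_2\|_2,$$
with $C$ independent of $N$. The integrating factor is $m^{-C}$. Take $N>C+1$, and sum (4.5) over the intervals on which $m$ doubles. Induction on $j$ gives $a_j\lesssim m^{N_j-}$.

Finally, $\Box((1-\chi_2)\phi_2)$ is the sum of $(1-\chi_2)f_2$ and an operator in $\ell^{-2}\mathrm{Diff}_V^1$, supported where $r\approx\ell$, applied to $\phi_2$. Its $F^j_\tau$ norm is $O(m(\tau)^{N_j-})$, so Lemma 5 gives the first bound in (4.4). The second follows from the first, (4.1), the bound $\omega\gtrsim m^C$ and (2.3). $\square$

We now estimate the right side of (3.1), for $k\ge6$ and small $\tau$. Let $\phi=P^{-1}f$ and $\tilde\phi=P^{-1}\tilde f$, with $\|f\|_*,\|\tilde f\|_*\le1$. Theorem 2 and (2.1) give
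$$F^k_\tau(e(\xi^a))\lesssim m(\tau)^{N_0+1}.\tag{4.6}$$
In the linear term, apply Lemma 4 with the factor containing $\phi$ in the role of $\psi$. Since $\xi^a\in\mathcal X_1^\nu$,
$$F^j_\tau\big((1-\chi_1)\mathcal N'(\xi^a)\phi\big)\lesssim m(\tau)^{N_j+\nu/2}\|f\|_*.\tag{4.7}$$

By Taylor's formula, each term in $Z^\alpha(\mathcal M(\phi)-\mathcal M(\tilde\phi))$, $|\alpha|\le k$, contains one factor derived from $\phi-\tilde\phi$ and at least one derived from $\phi$ or $\tilde\phi$. At most one of these factors carries more than $k-3$ fields $Z$, and it plays the role of $\psi$ in Lemma 4. Terms involving derivatives of $Q$ are supported in $\mathcal I$, where the pointwise bounds in (6.1) suffice. Their coefficients are $O(m^{-d})$ if $d$ is large. By (4.4) and (2.3),
$$F^k_\tau\big(\mathcal M(\phi)-\mathcal M(\tilde\phi)\big)\lesssim m(\tau)^{2N-3d}\|f-\tilde f\|_*\le m(\tau)^{N_0+1}\|f-\tilde f\|_*,\tag{4.8}$$
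provided $N\ge(k+3)d+1$.

## 5. The Blow Up Construction: Proof of Theorem 1

**Existence.** Fix an integer $k\ge3\nu+21$. Choose $d$ and $N$ as in Section 4, with also $N\ge\nu+3d$. For $T\ll\tau_0$, consider the map
$$f\longmapsto-\chi(\rho/T)\Big(e(\xi^a)+(1-\chi_1)\mathcal N'(\xi^a)P^{-1}f+\mathcal M(P^{-1}f)\Big).\tag{5.1}$$
The $Z$ derivatives of the cutoff are bounded independently of $T$, and only $\tau\lesssim T$ contributes to the norm. Each of (4.6)–(4.8) has a positive power of $m(\tau)$ to spare. For small $T$, (5.1) is thus a contraction of the unit ball of $\|\cdot\|_*$. Its fixed point gives a solution
$$U=\operatorname{Exp}_Q\xi,\qquad\xi=\xi^a+P^{-1}f,$$
on $\{t>0,\ \rho<T\}$. It is continuous and locally $H^1$. Off the cone $q=0$ it is $C^{k-1}$, up to $t=0$.

**Extension to $M$.** The Cauchy data of $\xi$ at $t=0$, $0<r<T$, are those of $\xi^a$, so they are smooth and small. Multiply them by a cutoff which equals $1$ for $T/16\le r\le T/2$ and is supported in $T/32<r<3T/4$. Classical local existence gives a smooth solution $u$ of the wave map equation (2.5) for $0\le t\le t_0\ll T$. By uniqueness in domains of dependence, it agrees with $U$ for $T/8\le r\le T/4$ and vanishes for $r\ge7T/8$. Patching the two solutions and extending by $\infty$ defines $U$ on $(0,t_0]\times M$.

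**Regularity.** In case (P), Lemma 7 applies with every $\gamma<\nu$, which proves (i).

In case (F) it applies with every $\gamma$, so $(U,\partial_tU)$ is continuous in $H^4_{\rm loc}\times H^3_{\rm loc}$. Repeat the contraction with a larger $k$ and a smaller $T$. By the causality statement in Lemma 2, the two sequences of Picard iterates starting at $f=0$ agree on a fixed $\Omega_\tau$. So do their limits.

Hence, for any $s$, the data of $U$ lie in $H^{1+s}\times H^s$ on a fixed neighborhood of $p$ at all sufficiently small $t>0$. Outside a smaller neighborhood they are smooth for small $t$, by the local existence argument above. Classical persistence of regularity carries this to all of $(0,t_0]$. Thus $U$ is smooth.

**Asymptotics.** In $\mathcal I$ we have $|\xi|\lesssim m^{\nu-}$ and
$$|\partial(U-Q)|\lesssim|D\xi|+|\xi||\partial Q|\lesssim\ell^{-1}m^{\nu-}.$$
The time slices of $\mathcal I$ have area $O(\ell^2)$. On the rest of the disc in (ii) we have $v<3t$, and (6.1) bounds both norms of $U-Q$ by $m(3t)^{\nu-}$. Direct integration bounds the contribution of $Q-Q_\mu$ by
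$$Cb\,(1+\log(t/\ell))^{1/2}\lesssim m^{\nu-}.$$
This proves (ii). Finally, $\|\partial_tQ_\mu\|_{L^2(r<t)}\lesssim m^{\nu-}$, and the Dirichlet energy of $Q_\mu$ on this disc tends to the area of the target. $\square$

**Proof of Corollary 1.** Take $\ell=t$ and $\mu=t^{1+\nu}$. The group $O(2)$ acts on $z$ and $w$ simultaneously, by rotations and conjugation. Choose the auxiliary metric invariant, and average each linear correction in Section 2 over this group. The map (5.1) preserves equivariance, so $U$ is co-rotational.

It remains to track the logarithm. In Step 0 we now have $g_0=y\,a(t,|y|)$, where $t^2a$ is a symbol of order $0$. We can take $\psi_0=y\,\Psi(t,|y|)$, with
$$\Psi(t,R)=-\mu^2\int_0^R\frac{1}{\kappa(s)s^3}\int_0^s\kappa(\sigma)\,a(t,\sigma)\,\sigma^3\,d\sigma\,ds.$$
This gives $\xi_1=O_V(t^\nu|\log t|\,\omega)$. The second line of (2.10) lies in $\mathcal Y_0^{\nu'}$, where $\nu'=\nu+\min(\nu,1)$. The first line is supported in $\mathcal I$ and is $O_V(t^{\nu-2}|\log t|\,\omega^{1/2})$.

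Apply Steps 1–3 to the first line with the exact weight $t^\nu|\log t|$ in place of $m^{\gamma-}$. Step 1 loses nothing for half-integer $j$, since we may take $\delta=0$. Step 2 and Lemma 5 lose nothing either. The only possible loss in Lemma 6 comes from the primitives of $c_{\pm2}$, and these coefficients vanish by equivariance.

All other corrections, including $P^{-1}f$, decay with a strictly larger power of $t$. So (ii) holds with right side $Ct^\nu|\log t|$, and $|\partial_{t,r}\mathcal R|\lesssim t^{\nu-1}|\log t|$ in $\mathcal I$. Since $\mathcal R(t,0)=0$, these bounds also control $\mathcal R/r$. $\square$

## 6. Appendix

Let $\Sigma^a$ denote the symbols of order $a$ on $\mathbb C$, that is, the functions with $|\partial^\alpha f|\lesssim\langle y\rangle^{a-|\alpha|}$.

**Lemma 3.** *For each integer $n\ge-1$, the operator $\partial_{\bar y}$ has a linear right inverse which maps $\Sigma^a$ continuously to $\Sigma^{a+1}$ for all $a\in(n-1,n)$. The same holds for $n=-2$ on symbols of integral zero. Both statements also hold for $\partial_y$.*

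*Proof.* For $n\ge-1$ use
$$\frac1\pi\int_{|\zeta|<1}\frac{f(\zeta)}{y-\zeta}\,dA+\frac1\pi\int_{|\zeta|>1}\Big(\frac y\zeta\Big)^{n+1}\frac{f(\zeta)}{y-\zeta}\,dA.$$
For $n=-2$ use the Cauchy transform. When $\int f=0$, its kernel may be multiplied by $\zeta/y$. In both cases the result is locally bounded, and it is $O(|y|^{a+1})$ at infinity because
$$\int|\zeta|^{a-n-1}|y-\zeta|^{-1}\,dA=C|y|^{a-n}.$$
Interior elliptic estimates on discs of radius $\langle y\rangle/2$ bound the derivatives. Conjugation gives the result for $\partial_y$. $\square$

A *null form* is a bilinear form $\mathcal B$ on covectors, with coefficients in $S^0$, such that $\mathcal B(dq,dq)=0$ on $\{q=0\}$. Both $\mathbf g^{-1}$ and $\rho^{-1}(\mathbf g^{-1}-\mathbf g_{\rm flat}^{-1})$ are null forms.

**Lemma 4.** *Lie derivatives of null forms along the fields $Z$ are null forms. For a null form $\mathcal B$, the operator $\rho\,\mathcal B^{\alpha\beta}\partial_\alpha\partial_\beta$ is a sum of terms $S^0\partial Z$ and $S^0\partial$. Moreover,*
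$$\|u\|_{L^\infty(B_\tau)}+\tau\|\partial u\|_{L^\infty(B_\tau\setminus K_\tau)}+\tau^{\frac12}\|\partial u\|_{L^2_qL^\infty(K_\tau)}\lesssim E^2_\tau(u),\tag{6.1}$$
$$F_\tau(\mathcal B(du,d\psi))\lesssim E^3_\tau(u)E_\tau(\psi),\qquad F_\tau(\psi\,\mathcal B(du,d\tilde u))\lesssim E^3_\tau(u)E^3_\tau(\tilde u)E_\tau(\psi).\tag{6.2}$$

*Proof.* Each $Z$ is tangent to the cone $q=0$, which gives the first claim. Away from the cone, the fields $Z$ span $\rho\partial$ over $S^0$. Near it, they span $\rho\partial_{\tan}$ and $q\partial$. In the frame $(\partial_t-\partial_r,\partial_{\tan})$, the doubly transversal coefficient of $\mathcal B$ lies in $(q/\rho)S^0$. This gives the second claim, and on $K_\tau$ it gives
$$|\mathcal B(du,d\psi)|\lesssim\tau^{-1}|Zu||\partial\psi|+|\partial u||\partial_{\tan}\psi|.$$

Rescale to $\tau=1$. Off $K_\tau$, all the estimates follow from $H^2\subset L^\infty$. On $K_\tau$, use the coordinates $(q,v,\theta)$. The fields $\partial_v,\partial_\theta$ are combinations of the $Z$, so Sobolev embedding in $(v,\theta)$, and then in $q$, gives (6.1). The trace inequality and the definition of $E_\tau$ give
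$$\|\psi\|_{L^\infty_qL^2}+\|\partial_{\tan}\psi\|_{L^\infty_qL^2}\lesssim E_\tau(\psi).$$
Now (6.2) follows from Hölder's inequality, pairing $L^\infty$ with $L^2$ and $L^2_qL^\infty$ with $L^\infty_qL^2$. $\square$

These estimates also hold for sections. Near the cone the connection is trivial, and elsewhere Sobolev embedding follows from $|\partial|\phi||\le|D\phi|$.

Let $\Box_0$ be the flat wave operator. By Lemma 4, $\Box-\Box_0$ is a sum of terms $S^0\partial Z$ and $S^0\partial$. This class is stable under commutation with $Z$, and $[\Box_0,Z]$ is a constant multiple of $\Box_0$. Therefore
$$\Box Z^\alpha u=Z^\alpha\Box u+\sum_{|\beta|<|\alpha|}c_\beta Z^\beta\Box u+\sum_{|\beta|\le|\alpha|}S^0\,\partial Z^\beta u.\tag{6.3}$$

**Lemma 5.** *If $u$ is smooth and vanishes near the origin, then*
$$E^k_\tau(u)\lesssim\sum_{i\ge0}F^k_{2^{-i}\tau}(\Box u)+\sum_{|\alpha|\le k+1}\big\|r^{|\alpha|-1}\partial^\alpha u(0,\cdot)\big\|_{L^2(v<\tau)}.\tag{6.4}$$
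*If $F^k_\tau(f)\lesssim m(\tau)^\gamma$ with $\gamma>0$, then $\Box u=f$ has a solution with zero data which satisfies (6.4) without the last sum. In particular $E^k_\tau(u)\lesssim m(\tau)^\gamma$.*

*Proof.* The derivatives of $\mathbf g$ are bounded, and the future boundary of $\Omega_\tau$ is null. The standard energy inequality, (6.3) and Gronwall's lemma bound the energy of $Z^\alpha u$, $|\alpha|\le k$, on every time slice of $\Omega_\tau$. The bound involves the data and the norms $\|Z^\beta\Box u\|_{L^1_tL^2_x(\Omega_\tau)}$. By Cauchy–Schwarz, the latter are controlled by the first sum in (6.4).

The energy inequality on the part of $\Omega_\tau$ outside the future cone of $(q_0,0)$ bounds the flux term in $E_\tau$. Integration in $t$ bounds the undifferentiated term. This proves (6.4).

For zero data, the equation expresses $\partial^\alpha u(0,\cdot)$ through derivatives of $f$ of order at most $k-1$. The trace inequality on each $B_\tau\cap\{r>2t\}$ then absorbs the last sum into the first.

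For general $f$, multiply by $1-\chi(n\rho)$ and mollify, at a scale chosen sufficiently small for each $n$. By Friedrichs' lemma, the resulting functions obey the same bounds uniformly in $n$. They converge to $f$ in the norm given by the first sum in (6.4), so the solutions converge. $\square$

Write $c\in\mathcal S^\gamma$ if $|(t\partial_t)^ic(t)|\lesssim m^{\gamma-}$ for all $i$.

**Lemma 6.** *Let $\gamma>0$ and $c_j\in t^{-|j|}\mathcal S^\gamma$ for $|j|\le2$. There is $u\in\mathcal X^\gamma$ with $\Box u=0$ and*
$$\partial_z^ju(t,0)=c_j(t),\qquad\partial_{\bar z}^ju(t,0)=c_{-j}(t),\qquad j=0,1,2.$$

*Proof.* We construct $u$ in the original smooth coordinates. They agree with the modified ones near the axis and for $r\ge3t$.

*Plane waves.* Let $e_\vartheta=(\cos\vartheta,\sin\vartheta)$ and $\Pi_\vartheta=\{x\cdot e_\vartheta=0\}$. Solve the eikonal equation with $\varphi=t$ on the timelike plane $\Pi_\vartheta$, choosing the root for which
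$$\varphi(t,x,\vartheta)=t+x\cdot e_\vartheta+O(r^2).$$
The function $\varphi$ is nondecreasing along future causal curves and equals $t$ on the axis. Hence $\varphi\le v$.

There is a smooth $A(t,x,\sigma,\vartheta)$ with $A(t,0,t,\vartheta)=1$ and
$$\Box\big(A\,\mathbf 1_{\varphi>\sigma}\big)=0$$
near the origin. This is the classical progressing wave construction (see [F]), which we recall. Solve
$$(2\nabla\varphi\cdot\nabla+\Box\varphi)a_n=-\Box a_{n-1},\qquad a_{-1}=0,$$
with $a_0=1$ and $a_n=0$ for $n\ge1$ on $\Pi_\vartheta$. Let $\tilde A$ be a Borel sum of $\sum a_n(\varphi-\sigma)^n/n!$. Then $\Box(\tilde A\mathbf 1_{\varphi>\sigma})$ is smooth and supported in $\{\varphi\ge\sigma\}$. Remove it by solving the wave equation with zero data at a fixed small negative time. The correction is smooth in all variables, and it is supported in $\{\varphi\ge\sigma\}$ by causality.

For $f_j\in\mathcal S^\gamma$, extended by zero to negative arguments, put $f(\sigma,\vartheta)=\sum_{|j|\le2}f_j(\sigma)e^{ij\vartheta}$ and
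$$\Phi(s,t,x,\vartheta)=\int_0^sA\,\partial_\sigma f\,d\sigma,\qquad u=\int_0^{2\pi}\Phi(\varphi,t,x,\vartheta)\,d\vartheta.$$
Then $\Box u=0$.

*The values on the axis.* There $\partial_z\varphi=\frac12e^{-i\vartheta}$. Write $\mathbf f=(f_j)$ and integrate by parts in $\sigma$. For $j\ge0$, $\partial_z^ju(t,0)$ equals $2^{1-j}\pi f_j^{(j)}$, plus lower derivatives of $\mathbf f$ with smooth coefficients, plus a Volterra integral of $\mathbf f$. The same holds for $\bar z$ with $f_{-j}$. Using $a\mathbf f'=(a\mathbf f)'-a'\mathbf f$, we can write the five conditions as
$$\partial_t^{|j|}\Big(f_j(t)+\int_0^tk_j(t,\sigma)\cdot\mathbf f(\sigma)\,d\sigma\Big)=\frac{2^{|j|-1}}\pi\,c_j(t),$$
with smooth kernels $k_j$.

Each $c_j$ has a $|j|$-fold primitive in $\mathcal S^\gamma$. One integrates from $0$, except for the first integration of $c_{\pm2}$ in case (P) with $\gamma\le1$, which starts from a fixed positive time. What remains is a Volterra system of the second kind. By Gronwall's lemma and differentiation of the system, its solution lies in $\mathcal S^\gamma$.

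*The bound on $u$.* All the functions $(s\partial_s)^i\partial_{t,x,\vartheta}^\alpha\Phi$ vanish for $s<0$ and are $O(m(s)^{\gamma-})$ for $s>0$. For $r\ge3t$ we have $\varphi^2+(\partial_\vartheta\varphi)^2\gtrsim r^2$. So for $Y=r\partial_\alpha$ we can write
$$Y\varphi=a\,\varphi+a'\,\partial_\vartheta\varphi,$$
with $a,a'\in S^0$ smooth in $\vartheta$. When $Y$ falls on the phase in the formula for $u$, the first term produces $s\partial_s\Phi$, and the second can be integrated by parts in $\vartheta$. Iterating, and using $\varphi\le v$, we obtain
$$|\partial^\alpha u(0,x)|\lesssim r^{-|\alpha|}m(v)^{\gamma-}.$$
These bounds hold uniformly when $f$ is replaced by $(1-\chi(n\sigma))f$. The corresponding waves are smooth, vanish near the origin, and converge uniformly to $u$. Applying (6.4) to them gives $u\in\mathcal X^\gamma$. $\square$

**Lemma 7.** *Suppose $E^k_\tau(u)\lesssim\tau^\gamma$, and the expression (2.5) vanishes for $|q|<t/2$. If $0<s<\gamma$ and $3s+12\le k$, then near the cone $(u,\partial_tu)$ is continuous in small $t>0$ with values in $H^{1+s}\times H^s$.*

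*Proof.* Use the coordinates $(t,q,\theta)$, and let $Y$ range over $t\partial_t$ and $\partial_\theta$. By our choice of coordinates,
$$\mathbf g^{qq}=\mathbf g^{q\theta}=0,\qquad\mathbf g^{qt}\in-1+S^1,\qquad\Box q\in-r^{-1}+S^0.$$
The equation therefore reads
$$\Big(\partial_t+\frac1{2r}+a\Big)\partial_qu=t^{-2}H,\qquad a\in S^0+\tilde\Gamma(u)\partial_tu,$$
where $H$ is an $S^0$ combination of $Yu$, $Y^2u$ and $\tilde\Gamma(u)\,Yu\,Yu$. Put $\zeta=\chi(8|q|/t)$ and $\Psi=r^{1/2}\zeta\,\partial_qu$. For fixed $q\ne0$, $\Psi$ vanishes at small times. Hence
$$\Psi(t)=\int_0^t\exp\Big(-\int_{t'}^ta\,dt''\Big)\,\tilde H(t')\,dt',\qquad\tilde H=r^{1/2}\big(t^{-2}\zeta H+\partial_t\zeta\,\partial_qu\big).\tag{6.5}$$

Consider the bounds
$$\sup_\theta\big\|(Y^\alpha u)(t,t\,\cdot,\theta)\big\|_{H^n(-\frac12,\frac12)}\lesssim t^\gamma.\tag{6.6}$$
By (6.1) they hold for $n=1$ and $|\alpha|\le k-3$. Away from $q=0$, the bounds at the higher orders needed below follow directly from the hypothesis.

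Assume (6.6) for an integer $n\ge1$. As a function of $q/t'$, $\tilde H(t')$ is supported in $[-\frac14,\frac14]$ and has $H^n$ norm $O(t'^{\gamma-3/2})$. In the same variable, the exponent in (6.5) has $H^n$ norm at most
$$C\int_{t'}^t(1+t''^{\gamma-1})\,dt''\lesssim1.$$
Since $H^n$ is an algebra, the integrand has $H^n$ norm $O(t'^{\gamma-3/2})$. Rescaling to the variable $q/t$, we obtain for $0\le\sigma\le n$ with $\sigma<\gamma$
$$\|\Psi(t,t\,\cdot,\theta)\|_{H^\sigma}\lesssim\int_0^tt'^{\gamma-\frac32}(t'/t)^{\frac12-\sigma}\,dt'\lesssim t^{\gamma-\frac12}.$$
The same bound holds for $Y^\alpha\Psi$: differentiate (6.5) in $\theta$, and use the transport equation for $t\partial_t$. Thus (6.6) holds with $H^{1+\sigma}$ in place of $H^n$, for two fewer fields $Y$.

After at most $\lceil s\rceil$ steps we reach $H^{1+s}$ in $q$, with more than $s+3$ derivatives in $(t,\theta)$ remaining. The coordinates are smooth for $t>0$, so the lemma follows. $\square$

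## References

[BMP] H. Bahouri, A. Marachli, G. Perelman, Blow up dynamics for the hyperbolic vanishing mean curvature flow of surfaces asymptotic to a Simons cone, *J. Eur. Math. Soc.* 23 (2021).

[Ca] C. Cârstea, A construction of blow up solutions for co-rotational wave maps, arXiv:0908.1201.

[Co] M. J. Colbrook, Harmonic spheres and singularities of critical wave maps, arXiv:2612.25611.

[DHKS] R. Donninger, M. Huang, J. Krieger, W. Schlag, Exotic blowup solutions for the $u^5$ focusing wave equation in $\mathbb R^3$, *Michigan Math. J.* 63 (2014).

[EM] M. Engelstein, D. Mendelson, Non-uniqueness of bubbling for wave maps, arXiv:2005.14128.

[F] F. G. Friedlander, *The Wave Equation on a Curved Space-Time*, Cambridge University Press, 1975.

[G] C. Gao, Full blow-up range for co-rotational wave maps to surfaces of revolution, arXiv:1409.0672.

[GK] C. Gao, J. Krieger, Optimal polynomial blow up range for critical wave maps, *Commun. Pure Appl. Anal.* 14 (2015).

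[JK] J. Jendrej, J. Krieger, Concentric bubbles concentrating in finite time for the energy critical wave maps equation, arXiv:2501.08396.

[JLR] J. Jendrej, A. Lawrie, C. Rodriguez, Dynamics of bubbling wave maps with prescribed radiation, arXiv:1908.08512.

[Je] U. Jeong, Quantized slow blow-up dynamics for the energy-critical corotational wave maps problem, arXiv:2312.16452.

[Ka] I. Kadar, Smooth finite time singularity formation without quantization, arXiv:2603.14985.

[KMS] J. Krieger, S. Miao, W. Schlag, A stability theory beyond the co-rotational setting for critical wave maps blow up, arXiv:2009.08843.

[KP] J. Krieger, J. M. Palacios, Long finite time bubble trees for two co-rotational wave maps, arXiv:2602.22825.

[KST] J. Krieger, W. Schlag, D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, *Invent. Math.* 171 (2008).

[LR] J. Luk, I. Rodnianski, Local propagation of impulsive gravitational waves, *Comm. Pure Appl. Math.* 68 (2015).

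[NS] J. Nahas, S. Shahshahani, Blow up for critical wave equations on curved backgrounds, arXiv:1303.1967.

[RR] P. Raphaël, I. Rodnianski, Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang–Mills problems, *Publ. Math. IHÉS* 115 (2012).

[RS] I. Rodnianski, J. Sterbenz, On the formation of singularities in the critical $O(3)$ $\sigma$-model, *Ann. of Math.* 172 (2010).

[Sh] S. Shahshahani, Renormalization and blow-up for wave maps from $S^2\times\mathbb R$ to $S^2$, *Trans. Amer. Math. Soc.* 368 (2016), 5621–5654; arXiv:1203.4722.

[St] M. Struwe, Equivariant wave maps in two space dimensions, *Comm. Pure Appl. Math.* 56 (2003).
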